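\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{natbib}
\usepackage{tcolorbox}
\setcitestyle{authoryear,open={(},close={)}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}
\title{Perfect sampling from strongly log-concave targets at nearly linear cost}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Adaptive rejection sampling gives exact, independent draws from a log-concave density, but only in very low dimension. Samplers based on piecewise deterministic Markov processes (PDMPs) scale far better, but their output is correlated and has the right law only in the limit. We show that exactness and good scaling can be had together. For every smooth, strongly log-concave target on $\R^d$ with condition number $\kappa$, we produce a draw with exactly the target law from $O(\kappa d\log \kappa d)$ expected evaluations of the unnormalised density. No gradients are used, and the dependence on $d$ is optimal up to the logarithm. If the conditional independence graph has bounded degree, an exact draw takes expected time $O(\kappa d\log^{3/2}\kappa d)$, with no weak-dependence or monotonicity condition. The method runs an ordinary Markov chain and then certifies that a stationary copy, which has not been simulated, has merged with it. The copy is constructed only in the rare event that the certificate fails.
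\end{abstract}

\section{Introduction}

Much of the appeal of the Bouncy Particle Sampler \citep{bps} and the Zig-Zag sampler \citep{zz} is that they can be simulated without discretisation error. \citet{sf} made this simulation systematic by applying the envelopes of adaptive rejection sampling \citep{gw,gt} to the event rates. They found empirically that, on a sparse model, local PDMPs have a cost per effective sample that is roughly linear in the dimension. Their comparison with adaptive rejection sampling also shows what is lost in the move to many dimensions: exact independent draws are replaced by a correlated trajectory, which carries a bias from its starting point.

This paper asks whether that loss is necessary. For smooth, strongly log-concave targets the answer is no. An exact draw costs a nearly linear number of density evaluations, and nearly linear total time if the target is sparse.

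Recent complexity results for this class of targets allow an error in the law of the output. This is so for the bounds on PDMPs of \citet{lw}, \citet{ll} and \citet{cclz}, for the path-space rejection method of \citet{ccrz}, and for the sampler of \citet{oai}, which reaches total variation error $1/10$ with subpolynomially many full gradients. The closest benchmark for us is \citet{alz}, who show that the Gibbs sampler reduces relative entropy by a factor $\epsilon$ in $O(\kappa d\log(1/\epsilon))$ coordinate updates. Our bound is of the order that theirs has for $\epsilon=1/(\kappa d)$, but the error is zero.

Exact multivariate generators based on tangent hyperplanes were given by \citet{leydold} and \citet{hormann}, and are designed for small $d$. Rejection from a Gaussian envelope can need $\kappa^{d/2}$ trials. Coupling from the past \citep{pw} extends in principle to geometrically ergodic chains \citep{kendall}, but this does not give a polynomial cost. \citet{vn} samples exactly from a Gaussian tilted by $e^f$, for Lipschitz $f$, at a dimension-free cost that is exponential in the squared Lipschitz constant. For discrete sparse models, \citet{fgy} and \citet{aj} obtain linear time under strong spatial mixing and a restriction on the growth of the graph.

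Nearest in spirit to our work is \citet{gmpp}, who make a rapidly mixing chain on a finite space $\Omega$ perfect by means of a rare brute-force correction. The chain must be run until its error is exponentially small, which costs a factor of at least $\log|\Omega|$ over its relaxation time. The analogous factor here would be a further power of $d$. We avoid it by constructing a correction of polynomial cost. The idea of simulating one path first and imputing coupled paths afterwards is from \citet{fill}, and that of contracting two chains before a single attempt to merge them is from \citet{rr}.

Section 2 states the results, and Section 3 collects the simulation tools that we need. Section 4 gives the main construction. Section 5 applies it to black-box targets and to sparse targets, and Section 6 discusses limitations.

\section{Sampling from a log-concave target}

\subsection{Targets and cost}

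The target is $\pi(x)\propto\exp(-U(x))$ on $\R^d$, where the potential $U$ is twice continuously differentiable, with minimiser $x_*$ and minimum $U_*$. We assume throughout that constants $0<m\le L$ and a point $x_0$ are known with
\begin{equation}\label{eq:ass}
mI\preceq\nabla^2U(x)\preceq LI\quad\text{for all }x,\qquad U(x_0)\le U_*+d .
\end{equation}
A suitable $x_0$ can be found by a preliminary optimisation. The condition number is $\kappa=L/m$. We use the usual real-number model of random variate generation \citep{devroye}, in which arithmetic, elementary functions, rounding and uniform variates have unit cost. An \emph{exact sampler} is an algorithm that halts almost surely and whose output has law $\pi$. We write $|\cdot|$ for the Euclidean norm and $\varphi$ for the standard Gaussian density on $\R^d$.

\subsection{Global and local results}

\begin{theorem}\label{thm:global}
There is an exact sampler for all targets satisfying \eqref{eq:ass} that accesses $U$ only through its values. The expected number of evaluations is at most $C\kappa d\log(2\kappa d)$, where $C$ is an absolute constant.
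\end{theorem}

Independent runs give independent draws. The following bound, proved in Appendix B, shows that the power of $d$ cannot be reduced.

\begin{prop}\label{prop:lower}
Any exact sampler for the targets satisfying \eqref{eq:ass} with $m=L=1$ makes at least $d/2-o(1)$ expected queries on some target. This holds even if a query may be either a value $U(x)$ or a directional derivative $\langle v,\nabla U(x)\rangle$.
\end{prop}

Local PDMPs exploit conditional independence, and we can do the same. Call $U$ \emph{$D$-local} if there are known sets $S_i\subseteq\{1,\dots,d\}$ with the following properties.
\begin{enumerate}
\item We have $i\in S_i$ and $|S_i|\le D$, and $j\in S_i$ if and only if $i\in S_j$.
\item The derivative $\partial_iU$ depends only on the coordinates in $S_i$.
\item Both $\partial_iU$ and the change in $U$ caused by altering $x_i$ can be computed in a time depending only on $D$.
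\end{enumerate}
An example is a Gaussian Markov random field prior on a graph of bounded degree, with a logistic or probit observation at each site.

\begin{theorem}\label{thm:local}
There is an exact sampler for all $D$-local targets satisfying \eqref{eq:ass} whose expected running time is at most $C_D\,\kappa d\log^{3/2}(2\kappa d)$, where $C_D$ depends only on $D$.
\end{theorem}

\subsection{The proximal sampler}

Both algorithms are built on the proximal sampler \citep{tp,lst}. For a step size $0<\eta\le1/L$ define
$$
F_y(x)=U(x)+\frac{|x-y|^2}{2\eta},\qquad R_y(x)\propto\exp(-F_y(x)).
$$
One step of the sampler is
\begin{equation}\label{eq:prox}
y_t=x_{t-1}+\sqrt\eta\,\xi_t,\qquad \xi_t\sim\Nor(0,I),\qquad x_t\sim R_{y_t}.
\end{equation}
This is a two-block Gibbs sampler, so it leaves $\pi$ invariant. We will measure the cost of a draw from $R_y$ against the weight
$$
w(y)=1+(U(y)-U_*)/d .
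$$

\section{Algorithms for exact simulation}

We use two known results. By a $p$-coin we mean a Bernoulli variable with mean $p$.

\begin{theorem}[\citealp{huber}]\label{thm:factory}
Let $a>1$ and $0<\epsilon<1$. There is an algorithm which, for every unknown $p$ with $ap\le1-\epsilon$, produces an $ap$-coin from at most $9.5a/\epsilon$ independent $p$-coins on average.
\end{theorem}

\begin{theorem}[\citealp{bez}; \citealp{joa}]\label{thm:reflect}
Let $\Delta\in\R^d$, and let $\xi\sim\Nor(0,I)$ and $V\sim\mathrm{Uniform}(0,1)$ be independent. Put $\xi'=\xi+\Delta$ if $V\le\varphi(\xi+\Delta)/\varphi(\xi)$, and $\xi'=\xi-2\langle\xi,\Delta\rangle\Delta/|\Delta|^2$ otherwise. Then $\xi'\sim\Nor(0,I)$.
\end{theorem}

We also need to be able to bound a random variable before it has been simulated. Fix an integer $N\ge\max\{d,100\}$. Certain uniform variables in our procedures will be called \emph{guards}, and a guard \emph{holds} if it exceeds $e^{-N}$. Whether a guard holds has nothing to do with the target.

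\begin{lemma}\label{lem:tail}
Let $\mu\propto e^{-F}$, where $N^{-1}I\preceq\nabla^2F\preceq2I$ and the minimiser $c$ of $F$ satisfies $|c|\le b$ for a known $b\ge N$. There is a procedure with one guard whose output has law $\mu$, and has norm at most $Nb$ whenever the guard holds. For every value of the guard it uses at most two evaluations of $F$, and at most three draws from $\mu$ on average.
\end{lemma}

\begin{proof}
Let $B=\{x:|x|\le Nb\}$. If the guard holds, return a draw from $\mu(\cdot\mid B)$, obtained by repeated sampling. Otherwise draw $X\sim\mu$ and, independently, $W\sim\Nor(0,8NI)$, whose density we call $q$. Return $W$ with probability
$$
a=\ind\{|X|_\infty\le\tfrac12\}\,\ind\{W\notin B\}\,\frac{\exp(N+F(X)-F(W))}{q(W)},
$$
and return a draw from $\mu(\cdot\mid B)$ if $W$ is not accepted.

When both indicators equal one, $F(X)-F(c)\le4b^2$ and $F(W)-F(c)\ge|W|^2/(8N)$. Hence
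$$
\log a\le N+4b^2+\tfrac d2\log(51N)-\frac{|W|^2}{16N}\le6b^2-\frac{Nb^2}{16}\le0 ,
$$
so $a$ is a probability. The mean of $e^{F(X)}\ind\{|X|_\infty\le\frac12\}$ is $1/\int e^{-F}$. Given that the guard fails, the accepted $W$ therefore has sub-probability density $e^N\mu\ind_{B^c}$. In particular $\mu(B^c)\le e^{-N}$, which gives the bound on the number of draws. The law of the output equals $\mu$ on $B^c$ and is proportional to $\mu$ on $B$, so it is $\mu$.
\end{proof}

\section{Perfect sampling with a hidden chain}

Let $N_0$ be a large absolute constant, and put
$$
N=\max\Big\{N_0,\ d,\ \Big\lceil\frac1{m\eta}\Big\rceil\Big\},\qquad
\ell=1+\Big\lceil\frac{14\log N}{m\eta}\Big\rceil,\qquad T=60\ell .
$$
The result of this section is that an exact draw from $\pi$ costs no more, up to a constant, than $T$ steps of the proximal sampler.

\begin{theorem}\label{thm:reduce}
Suppose that for every $y$ we can sample exactly from $R_y$ at expected cost at most $\Lambda w(y)$. Then Algorithm 1 below is an exact sampler for $\pi$, and its draws from the laws $R_y$ have expected total cost $O(\Lambda T)$. The rest of the algorithm uses, in expectation, $O(1)$ evaluations of $U$ and $O(dT)$ arithmetic operations.
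\end{theorem}

We translate and rescale so that $x_0=0$ and $\eta=1$. Then
$$
N^{-1}\le m\le L\le1,\qquad |x_*|\le\sqrt{2d/m}\le2N,\qquad (1+m)I\preceq\nabla^2F_y\preceq2I .
$$
The minimiser $c_y$ of $F_y$ solves $c_y+\nabla U(c_y)=y$, so convexity of $U$ gives
\begin{equation}\label{eq:mode}
|c_y-x_*|\le|y-x_*|.
\end{equation}
We take $N_0$ large enough for the numerical inequalities below, among them $T\le N^2$.

\subsection{Coupling the conditional draws}

Given a draw $x$ from $R_y$, we want a draw $x'$ from $R_{y'}$ that is certain to be close to $x$. The procedure may be slow, provided its cost is polynomial in $N$. Put $s=N^{-22}$ and $n=N/s^2=N^{45}$.

\begin{prop}\label{prop:couple}
There is a procedure with $nd+2$ guards that takes $(y,y',x)$ to a point $x'$ and has the following properties.
\begin{enumerate}
\item[(i)] If $x\sim R_y$, then $x'\sim R_{y'}$.
\item[(ii)] If all guards hold, $|x|,|y|\le N^4$ and $|y'|\le2N^4$, then
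$$|x-x'|\le\frac{|y-y'|}{1+m}+N^{-5}.$$
\item[(iii)] For all values of the guards it uses, on average, at most three draws from $R_{y'}$, $O(nd)$ evaluations of $U$ and $O(nd^2)$ arithmetic operations.
\end{enumerate}
\end{prop}

The idea is to run a Metropolis-adjusted Langevin chain away from $x$, replace its final state by a fresh draw from $R_{y'}$, and run back along the same noise. For this we write a Metropolis step as a measure-preserving map, in the manner of \citet{neal}.

Let $G$ be a fixed finite-difference approximation to $\nabla U$ with $|G-\nabla U|\le s$ everywhere. It costs $d+1$ evaluations. Put $G_y(z)=G(z)+z-y$, and define the leapfrog step with momentum reversal by
$$
\bar p=p-\tfrac s2G_y(z),\qquad z^+=z+s\bar p,\qquad p^+=-\bar p+\tfrac s2G_y(z^+).
$$
This is a volume-preserving involution. Its energy error is
$$
H=F_y(z^+)+\tfrac12|p^+|^2-F_y(z)-\tfrac12|p|^2 .
$$
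For $E>0$ define
$$
\Phi_y(z,p,E)=\begin{cases}(z^+,p^+,E-H)&\text{if }E>H,\\ (z,p,E)&\text{otherwise.}\end{cases}
$$
The map $\Phi_y$ is again a volume-preserving involution, and it conserves $F_y(z)+|p|^2/2+E$. It therefore preserves the law $R_y\otimes\Nor(0,I)\otimes\mathrm{Exp}(1)$. In Appendix A we check that if $K\ge1$, $|p|\le K$ and $s|G_y(z)|\le K$, then
\begin{equation}\label{eq:leap}
|z^+-z|\le2sK,\qquad|p^+|\le3K,\qquad|H|\le7s^2K^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:couple}]
Draw independent $p_j\sim\Nor(0,I)$ and $E_j\sim\mathrm{Exp}(1)$ for $j=1,\dots,n$, and proceed as follows.
\begin{enumerate}
\item[(a)] Put $z_0=x$. For $j=1,\dots,n$ let $(z_j,p_j',E_j')=\Phi_y(z_{j-1},p_j,E_j)$.
\item[(b)] Draw $z_n'\sim R_{y'}$ independently. If $|y'|\le2N^4$, do this by Lemma \ref{lem:tail} with $b=3N^4$, which is allowed by \eqref{eq:mode}.
\item[(c)] For $j=n,\dots,1$ let $z'_{j-1}$ be the position component of $\Phi_{y'}(z_j',p_j',E_j')$. Return $x'=z_0'$.
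\end{enumerate}

\emph{Law of the output.} Suppose $x\sim R_y$. Each step of (a) preserves the product law of the current position and the $n$ pairs. So the pairs $(p_j',E_j')$ are again independent with law $\Nor(0,I)\otimes\mathrm{Exp}(1)$, and they are independent of $z_n'$. Each step of (c) then preserves $R_{y'}$, which proves (i).

\emph{The guards.} One guard is that of Lemma \ref{lem:tail}. Generate each coordinate of each $p_j$ by the Box--Muller method, with a guard $V$ determining the radius $\sqrt{-2\log V}$. If these $nd$ guards hold, then $|p_j|\le\sqrt{2Nd}\le2N$ for all $j$.

Call $j$ \emph{irregular} if $E_j\le s^2N^{10}$. The number of irregular indices is binomial with mean at most $N^{11}$. By Chernoff's bound it exceeds $3N^{11}$ with probability at most $e^{-N}$. Generate this number by inverting its upper tail function at the last guard. Then choose the irregular indices uniformly, and draw the $E_j$ from their conditional laws. If this guard holds, there are at most $3N^{11}$ irregular indices. Property (iii) is now clear, and we assume the hypotheses of (ii).

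\emph{Size of the steps.} Put $h=s^2/2$. The map $z\mapsto z-h\nabla F_y(z)$ fixes $c_y$ and has Lipschitz constant at most $1-h(1+m)$. The same is true with $y'$ in place of $y$. Passes (a) and (c) start within $N^6$ of $c_y$ and $c_{y'}$ respectively.

Consider either pass, and suppose that its input momenta have norm at most $P\ge1$. Each step, accepted or not, increases the distance to the minimiser by at most $sP+hs\le2sP$. That distance therefore never exceeds $N^6+2NP/s$, and \eqref{eq:leap} applies throughout with $K=5NP$. In pass (a) we can take $P=2N$, which gives $|p_j'|\le30N^2\le N^3$. In pass (c) we can then take $P=N^3$. So in both passes
\begin{equation}\label{eq:small}
|z^+-z|\le sN^5,\qquad|H|\le\tfrac12s^2N^{10}.
\end{equation}
The distance bound for pass (a) also gives $|z_n-z_n'|\le N^{25}$.

\emph{Contraction.} Let $\delta_j=|z_j-z_j'|$. If $j$ is regular, then \eqref{eq:small} shows that step $j$ of (a) is accepted and that $E_j'>\frac12s^2N^{10}$. Hence step $j$ of (c) is accepted too. Since $\Phi_y$ is an involution,
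$$
z_{j-1}=z_j+sp_j'-hG_y(z_j),\qquad z'_{j-1}=z'_j+sp_j'-hG_{y'}(z'_j).
$$
Subtracting,
$$
\delta_{j-1}\le(1-h(1+m))\delta_j+h|y-y'|+2hs .
$$
Put $\bar\delta=|y-y'|/(1+m)+2s$. A regular step multiplies $(\delta_j-\bar\delta)_+$ by at most $1-h$, and by \eqref{eq:small} an irregular step adds at most $2sN^5$ to it. At least $n/2$ steps are regular, and $hn/2=N/4$. Therefore
$$
\delta_0\le\bar\delta+e^{-N/4}N^{25}+6sN^{16}\le\frac{|y-y'|}{1+m}+N^{-5}. \qedhere
$$
\end{proof}

\subsection{The hidden chain and its certificate}

Let $(\xi_t,y_t,x_t)_{t\le T}$ follow \eqref{eq:prox} from $x_0=0$. We call this the \emph{visible chain}. The times $\ell,2\ell,\dots,60\ell$ are \emph{checkpoints}, and each has an independent uniform variable $V_t$. The \emph{hidden chain} starts from $x_0'\sim\pi$, drawn by Lemma \ref{lem:tail} with $b=2N$. For $t=1,\dots,T$ it moves as follows.
\begin{enumerate}
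\item Put $y_t'=x_{t-1}'+\xi_t'$. At a checkpoint, $\xi_t'$ is obtained from $(\xi_t,V_t)$ by Theorem \ref{thm:reflect} with $\Delta=x_{t-1}-x'_{t-1}$. At other times $\xi_t'=\xi_t$.
\item If $y_t'=y_t$, put $x_t'=x_t$. Otherwise obtain $x_t'$ from $(y_t,y_t',x_t)$ by Proposition \ref{prop:couple}.
\end{enumerate}
Given the past of both chains, $\xi_t'$ is standard Gaussian. Given also $(y_t,y_t')$, we have $x_t\sim R_{y_t}$ and hence $x_t'\sim R_{y_t'}$. So the hidden chain is a stationary proximal sampler, and
\begin{equation}\label{eq:exact}
x_T'\sim\pi .
\end{equation}

We allot guards to every step, whether or not it uses them, so there are $M=1+T(nd+2)$ in all. The \emph{certificate} $\mathcal C$ is the event that
\begin{enumerate}
\item[(C1)] all $M$ guards hold;
\item[(C2)] $|\xi_t|\le2N$ and $|x_t|,|y_t|\le N^4$ for all $t\le T$;
\item[(C3)] $V_t\le1-N^{-2}$ for at least one checkpoint $t$.
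\end{enumerate}
None of these conditions refers to a state of the hidden chain.

\begin{prop}\label{prop:cert}
On $\mathcal C$ we have $x_T'=x_T$. Moreover $\mathbb P(\mathcal C^c)\le2N^{-120}$.
\end{prop}

\begin{proof}
Work on $\mathcal C$. The chains start at distance at most $2N^2$. A Gaussian step leaves their distance unchanged, except at a checkpoint, where it adds at most $4N$. As long as the distance is at most $N^3$, Proposition \ref{prop:couple}(ii) applies, and a conditional draw adds at most $N^{-5}$. Since $2N^2+240N+TN^{-5}\le N^3$, induction shows that it applies at every step.

Each checkpoint $t$ is preceded by $\ell-1$ ordinary steps, and $(1+m)^{\ell-1}\ge N^7$. Hence $\Delta=x_{t-1}-x'_{t-1}$ satisfies
$$
|\Delta|\le N^{-7}N^3+N^{-5}\,\frac{1+m}m\le3N^{-4},
$$
and so
$$
\frac{\varphi(\xi_t+\Delta)}{\varphi(\xi_t)}\ge1-|\Delta|(2N+1)\ge1-N^{-2}.
$$
At a checkpoint as in (C3) we therefore get $y_t'=y_t$, and the chains agree from then on.

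Condition (C1) fails with probability at most $Me^{-N}$, and (C3) with probability $N^{-120}$. For (C2), note that $\xi_t$ and $x_t-c_{y_t}$ both have conditional density at most $2^{d/2}\varphi$. Each has norm above $2N$ with probability at most $2^de^{-N^2}\le e^{-N}$. If none of these $2T$ events occurs, then by \eqref{eq:mode} each half-step increases the distance to $x_*$ by at most $2N$. All visible states then have norm at most $4N(T+1)\le N^4$. Finally $(M+2T)e^{-N}\le N^{-120}$.
\end{proof}

\begin{tcolorbox}
\textbf{Algorithm 1: An exact draw from $\pi$}
\begin{itemize}
\item[(a)] Run the visible chain for $T$ steps, and draw the $60$ variables $V_t$.
\item[(b)] Draw the index of the first failing guard, which is geometric with parameter $e^{-N}$. Condition (C1) holds if it exceeds $M$.
\item[(c)] If $\mathcal C$ holds, return $x_T$.
\item[(d)] Otherwise draw the guards given the index in (b), construct the hidden chain, and return $x_T'$. The draws from $\pi$ that Lemma \ref{lem:tail} needs for $x_0'$ come from independent calls to Algorithm 1.
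\end{itemize}
\end{tcolorbox}

\subsection{Correctness and cost}

\begin{proof}[Proof of Theorem \ref{thm:reduce}]
Suppose first that the recursive calls are answered by an oracle for $\pi$. By Proposition \ref{prop:cert}, the algorithm returns the value that $x_T'$ would take if the hidden chain were always constructed. By \eqref{eq:exact} its output has law $\pi$.

\emph{Cost of the visible chain.} For $x\sim R_y$, integration by parts gives $\E\langle\nabla U(x)+x-y,\,x-x_*\rangle=d$. We also have $U(x)-U_*\le\langle\nabla U(x),x-x_*\rangle$ and $2\langle x-y,x-x_*\rangle\ge|x-x_*|^2-|y-x_*|^2$. Since $\E|y_t-x_*|^2=\E|x_{t-1}-x_*|^2+d$, it follows that
$$
\E\,U(x_t)-U_*\le\tfrac32d+\tfrac12\E|x_{t-1}-x_*|^2-\tfrac12\E|x_t-x_*|^2 .
$$
Sum over $t$, and use $\E\,U(y_t)\le\E\,U(x_{t-1})+d/2$ together with \eqref{eq:ass}. This gives
$$
\sum_{t=1}^T\E\,w(y_t)\le3T+1+1/m\le5T .
$$
The conditional draws in step (a) thus cost at most $5\Lambda T$. The other work in (a)--(c) takes $O(dT)$ operations.

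\emph{Cost of the hidden chain.} Apart from conditional draws, step (d) uses $O(Tnd^2)=O(N^{49})$ evaluations and operations on average, and it is reached with probability at most $2N^{-120}$. For $X\sim\pi$, integration by parts gives $\E|X-x_*|^4\le d(d+2)/m^2\le3N^4$. Each $y_t'$ has the law of $X$ plus an independent standard Gaussian, so $\E\,w(y_t')^2=O(N^4)$. The conditional draws in (d) use fresh randomness. By Proposition \ref{prop:couple}(iii) and the Cauchy--Schwarz inequality, their expected cost is at most
$$
3\Lambda\sum_{t=1}^T\E\big[\ind_{\mathcal C^c}\,w(y_t')\big]=O(\Lambda TN^{-60}N^2)=O(\Lambda).
$$

\emph{Removing the oracle.} One call makes at most $6N^{-120}\le1/2$ recursive calls on average. Let $\mathcal A_k$ be the algorithm in which the calls at depth $k$ are answered by the oracle. By induction each $\mathcal A_k$ has output law $\pi$, so the estimates above apply to every call within it. The expected number of calls at depth $k$ is at most $2^{-k}$, and Algorithm 1 agrees with $\mathcal A_k$ unless such a call is made. Letting $k\to\infty$ shows that Algorithm 1 halts almost surely and is exact. Summing over depths at most doubles the expected cost.
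\end{proof}

\section{Applications}

It remains to sample from $R_y$. In each case we choose $\eta$ and then rescale to $\eta=1$ as before.

\subsection{Black-box targets}

Take $\eta=1/(2Ld)$, so that $L=1/(2d)$ after rescaling. At this step size, rejection from a tangent envelope accepts with constant probability \citep{lst}. However, the mean of the Gaussian proposal involves a gradient, which would cost $d$ evaluations. We show how to draw from the proposal without learning its mean. A closely related result, for Lipschitz tilts of a Gaussian, is due to \citet{vn}; the argument here is self-contained apart from Theorem \ref{thm:factory}.

\begin{lemma}\label{lem:gauss}
Let $g\in\R^d$ be unknown, with $|g|^2\le\omega$ for a known $\omega\ge1$. Suppose that one query returns $\langle g,v\rangle$, for a chosen $v$, to any chosen positive accuracy. With $O(\omega)$ expected queries we can fix a random vector $A\sim\Nor(g,I/2)$ in such a way that $A$ can afterwards be computed to any chosen accuracy with $J$ queries, where $\E J=O(\omega)$.
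\end{lemma}

\begin{proof}
Let $k=\lceil200\omega\rceil$. The sum of $k$ independent draws from $\Nor(g\sqrt{2/k},I)$, divided by $\sqrt{2k}$, has the required law. Each mean has norm at most $0.1$. We may add a known vector of norm $0.2$ to the mean and subtract it from the draw. So it suffices to treat $\Nor(g,I)$ with $O(1)$ queries when $\sigma=|g|\in[0.1,0.3]$.

A \emph{probe} is a fresh $Z\sim\Nor(0,I)$, and its \emph{response} is $r=\langle g,Z\rangle\sim\Nor(0,\sigma^2)$. Suppose for now that responses are known exactly. For two fresh probes and $a\ge0$,
\begin{equation}\label{eq:coin}
\mathbb P(r_1^2+r_2^2>a)=\exp(-a/(2\sigma^2)).
\end{equation}

\emph{Step 1: draw $S\sim\Nor(\sigma^2,\sigma^2)$.} Propose $S=\sqrt2\,r$ and accept it with probability $\exp(S-1-S^2/(4\sigma^2))$. The accepted value has the right law, and the acceptance rate is $2^{-1/2}e^{\sigma^2/2-1}\ge1/4$.

If $S<1$, the acceptance coin is the product of an $e^{S-1}$-coin and the coin \eqref{eq:coin} with $a=S^2/2$. If $j=\lfloor S\rfloor\ge1$, then \eqref{eq:coin} gives coins of mean
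$$
p=\exp(-S^2/(4j\sigma^2))\le e^{-2}.
$$
Theorem \ref{thm:factory} turns $O(1)$ of these into an $ep$-coin, and the acceptance probability equals $e^{S-1-j}(ep)^j$. A proposal thus costs $O(1+|S|)$ expected probes, and the whole step costs $O(1)$.

\emph{Step 2: build a vector with response $S$.} Draw fresh probes $Z_1,Z_2,\dots$ in pairs until $\rho^2=\sum_ir_i^2$ exceeds $S^2+1$. Given $S$, the number of pairs is one more than a Poisson variable with mean $(S^2+1)/(2\sigma^2)$, so it has a bounded second moment. Draw one more probe $Z_0$, and put
$$
b=(\rho,r_0),\qquad (\alpha_1,\alpha_2)=\frac{S\,b+\sqrt{|b|^2-S^2}\,(-r_0,\rho)}{|b|^2},\qquad
A=\frac{\alpha_1}\rho\sum_{i\ge1}r_iZ_i+\alpha_2Z_0 .
$$
Then $\langle g,A\rangle=S$, so the component of $A$ along $g/\sigma$ has law $\Nor(\sigma,1)$. The squared coefficients of the probes in $A$ sum to one. They depend only on responses and auxiliary uniform variables, and these are independent of the components of the probes orthogonal to $g$. So the orthogonal component of $A$ is standard Gaussian and independent of $S$. Hence $A\sim\Nor(g,I)$.

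\emph{Step 3: inexact responses.} The responses enter three kinds of decision. We find $\lfloor S\rfloor$; we compare a fresh $r_1^2+r_2^2$ with a function of earlier responses; and we compare a fresh uniform variable with such a function. Since $\sigma\in[0.1,0.3]$, in each case the conditional probability that the margin is below $\epsilon$ is $O(\epsilon)$.

The functions involved are explicit and locally Lipschitz, and $|r|\le|Z|$. One query for each response involved therefore computes them to any chosen accuracy. Using the accuracies $2^{-1},2^{-2},\dots$ in turn makes the decision correctly after $O(1)$ expected rounds. A decision in Step 1 involves at most three responses, and the $i$th decision in Step 2 involves $2i+1$. The expected number of queries is therefore $O(1)$. Once the decisions are made, $A$ is an explicit smooth function of $S$ and the responses of Step 2. One query for each of these computes $A$ to any chosen accuracy.
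\end{proof}

\begin{prop}\label{prop:global}
With $\eta=1/(2Ld)$, an exact draw from $R_y$ can be made with $O(w(y))$ expected evaluations of $U$.
\end{prop}

\begin{proof}
Put $\omega=\max\{1,(U(y)-U(x_0)+d)/d\}$. After rescaling,
$$
|\nabla U(y)|^2\le2L(U(y)-U_*)\le\omega\le w(y).
$$
We first find a point $z$ for which $g=y-z-\nabla U(z)$ satisfies $|g|^2\le\min\{\omega,d\}$. If $\omega\le d$, take $z=y$. Otherwise start from $z=y$ and repeatedly replace $z$ by $y-G(z)$, where $G$ is a finite-difference gradient with error at most $1/6$. Each iteration replaces $|g|$ by at most $|g|/2+1/4$. So $O(1+\log(\omega/d))$ iterations suffice, and they cost $O(\omega)$ evaluations.

Now
$$
R_y(z+u)\propto\varphi(u-g)e^{-Q(u)},\qquad Q(u)=U(z+u)-U(z)-\langle\nabla U(z),u\rangle,
$$
and $0\le Q(u)\le L|u|^2/2$. The chord slope $(U(z+\tau v)-U(z))/\tau$ is within $L\tau|v|^2/2$ of $\langle\nabla U(z),v\rangle$, so one evaluation of $U$ answers a query of Lemma \ref{lem:gauss}.

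In each trial, fix $A\sim\Nor(g,I/2)$ by that lemma, and compute $\hat A$ with $|\hat A-A|^2\le1/d$. Let $\varphi_a$ be the density of $\Nor(0,aI)$. Draw $u$ with density $\varphi_{(1+1/d)/2}(u-\hat A)$, and return $z+u$ with probability
\begin{equation}\label{eq:acc}
e^{-3/2}\,\frac{\varphi_{1/2}(u-A)}{\varphi_{(1+1/d)/2}(u-\hat A)}\,e^{-Q(u)} .
\end{equation}
The ratio of densities is at most $(1+1/d)^{d/2}\exp(d|A-\hat A|^2)\le e^{3/2}$, so \eqref{eq:acc} is at most one. We compare it with a uniform variable by computing it to accuracies $2^{-1},2^{-2},\dots$. This takes $O(1)$ expected rounds of $J+O(1)$ evaluations.

Averaging over $A$, the accepted $u$ has sub-probability density $e^{-3/2}\varphi(u-g)e^{-Q(u)}$. The output therefore has law $R_y$. By Jensen's inequality a trial succeeds with probability at least $\exp(-3/2-L(d+|g|^2)/2)\ge e^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
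Apply Theorem \ref{thm:reduce} with Proposition \ref{prop:global}. Here $\Lambda=O(1)$ and $1/(m\eta)=2\kappa d$, so $T=O(\kappa d\log(2\kappa d))$.
\end{proof}

\subsection{Local methods}

For a $D$-local target a much larger step is possible. Put
$$
\beta=\frac1{8D},\qquad r=2\sqrt{\log(12d)},\qquad\eta=\frac{\beta}{2\sqrt D\,rL}.
$$
However strong the dependence under $\pi$, the coordinates of $R_y$ are then weakly dependent on a box that holds most of its mass. On this box we use coupling from the past in the form given by \citet{hs}.

\begin{prop}\label{prop:local}
With this $\eta$, an exact draw from $R_y$ can be made in expected time $O_D(d\,w(y))$.
\end{prop}

\begin{proof}
After rescaling, $L=\beta/(2\sqrt D\,r)$.

\emph{Centring.} Start from $c=y$. While some $i$ has $|\partial_iF_y(c)|>\beta/2$, replace $c_i$ by $c_i-\partial_iF_y(c)/2$. Each move lowers $F_y$ by at least $\beta^2/16$, and the total decrease is at most $U(y)-U_*$. A move changes at most $D$ partial derivatives. Keeping a list of the offending indices, this stage takes time $O_D(d\,w(y))$.

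In the variable $u=x-c$, the law $R_y$ becomes $\mu(u)\propto\exp(-|u|^2/2-W(u))$, where $\nabla W(0)=\nabla F_y(c)$ and $\nabla^2W(u)=\nabla^2U(c+u)$. The function $\partial_iW$ is $L$-Lipschitz and depends on at most $D$ coordinates. Hence
\begin{equation}\label{eq:W}
|\partial_iW(u)|\le\tfrac\beta2\big(1+|u|_\infty/r\big).
\end{equation}

\emph{Sampling on a box.} Let $B=[-r,r]^d$, and consider the systematic-scan Gibbs sampler for $\mu(\cdot\mid B)$. By \eqref{eq:W}, the conditional density of $u_i$ is proportional to $\exp(-t^2/2-\psi(t))$ on $[-r,r]$, where $|\psi(t)|\le\beta|t|$ and $\psi$ depends only on the other coordinates in $S_i$. Sample it by rejection: propose $t$ with density proportional to $\exp(-t^2/2+\beta|t|)$ on $[-r,r]$, and accept if a uniform $V$ satisfies $V\le\exp(-\beta|t|-\psi(t))$.

Call an update \emph{free} if its first proposal has $V\le e^{-2\beta|t|}$. The result of a free update does not depend on the other coordinates. Under the proposal, $|t|$ is a $\Nor(\beta,1)$ variable conditioned to lie in $[0,r]$, so $\E|t|\le1$. Updates therefore fail to be free independently, each with probability at most $2\beta=1/(4D)$.

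Index the sweeps by the negative integers, and evaluate the $d$ updates of the last sweep recursively, storing the random variables as they are drawn. A free update is evaluated at once. Any other update first evaluates the latest earlier updates of its at most $D$ neighbours. There are at most $dD^k$ chains of $k$ such requests, and each occurs with probability at most $(4D)^{-k}$. So the recursion ends in expected time $O_D(d)$. Its result agrees with the final state of a stationary Gibbs sampler started $k$ sweeps in the past, with probability tending to one as $k\to\infty$. The result thus has law $\mu(\cdot\mid B)$.

\emph{Restoring the tails.} With probability $1/2$ return a draw from $\mu(\cdot\mid B)$. Otherwise draw $X\sim\mu$ by a recursive call, a uniform index $i$, and $t\sim\Nor(0,4)$, whose density we call $q$. Let $X'$ be $X$ with $X_i$ replaced by $t$. Return $X'$ with probability
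$$
a=2d\;\ind\{|X_i|\le\tfrac12\}\;\ind\Big\{|t|>r,\ |t|>\max_{j\ne i}|X_j|\Big\}\;\frac{\mu(X')}{\mu(X)\,q(t)},
$$
and return a draw from $\mu(\cdot\mid B)$ if $X'$ is not accepted.

When both indicators equal one, \eqref{eq:W} gives $|W(X')-W(X)|\le2\beta t^2/r\le t^2/8$. Also $1/q(t)\le5.1\,e^{t^2/8}$. Hence
$$
a\le10.2\,d\,e^{1/8}e^{-t^2/4}\le12d\,e^{-r^2/4}=1 .
$$
Integrating over $X_i$ and summing over $i$, the accepted $X'$ has sub-probability density $2\mu\ind_{B^c}$ within this branch. As in Lemma \ref{lem:tail}, the output has law $\mu$. There is one recursive call with probability $1/2$, so the recursion is justified as in the proof of Theorem \ref{thm:reduce}, and it doubles the expected cost at most.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Apply Theorem \ref{thm:reduce} with Proposition \ref{prop:local}, measuring cost by running time. Here $\Lambda=O_D(d)$ and $1/(m\eta)=16D^{3/2}r\kappa$, so $T=O_D(\kappa\log^{3/2}(2\kappa d))$. Algorithm 1 uses $U$ only through differences of its values, and these can be computed in time $O_D(d)$ by changing one coordinate at a time.
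\end{proof}

\section{Conclusion}

For smooth, strongly log-concave targets, the nearly linear scaling seen for local PDMPs can be achieved with exact, independent draws. At bounded condition number, Theorem \ref{thm:global} and Proposition \ref{prop:lower} determine the number of density evaluations needed for such a draw up to a single logarithm. Theorem \ref{thm:reduce} is modular: any cheaper exact sampler for $R_y$ gives a cheaper exact sampler for $\pi$.

These are complexity results, and we have not implemented the algorithm. The constants are large, and step (d) is extremely slow on the rare occasions when it is needed. We do not know whether the factor $\kappa$ can be reduced to $\sqrt\kappa$. Our chain is reversible, whereas PDMPs achieve such a speed-up for approximate sampling \citep{ll,cclz}; carrying it over would need a certificate of merging at the accelerated rate. Finally, \eqref{eq:ass} excludes potentials of unbounded curvature, such as the Poisson models studied by \citet{sf}.

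\appendix

\section{Bounds for one leapfrog step}

We prove \eqref{eq:leap}. Write $u=z^+-z=s\bar p$, $g_0=G_y(z)$ and $g_1=G_y(z^+)$. Since $|\bar p|\le3K/2$, we have $|u|\le2sK$. The gradient of $F_y$ is $2$-Lipschitz, so
$$
|g_1-g_0|\le2|u|+2s\le6sK .
$$
Hence $s|g_1|\le2K$ and $|p^+|\le3K$. Substituting $p=\bar p+sg_0/2$ and $p^+=-\bar p+sg_1/2$ gives
$$
H=\Big[F_y(z^+)-F_y(z)-\tfrac12\langle u,g_0+g_1\rangle\Big]+\frac{s^2}8\big(|g_1|^2-|g_0|^2\big).
$$
With exact gradients the bracket would be half the difference of two first-order Taylor remainders, each lying in $[0,|u|^2]$. Its absolute value is therefore at most $|u|^2/2+s|u|\le4s^2K^2$. The last term has absolute value at most $(s^2/8)(6sK)(3K/s)\le3s^2K^2$. \qed

\section{Proof of Proposition \ref{prop:lower}}

Let $U_a(x)=|x|^2/2-\langle a,x\rangle$ and $x_0=0$. The target is $\Nor(a,I)$, and \eqref{eq:ass} holds when $a$ lies in the ball $B=\{|a|^2\le2d\}$. Suppose a sampler is exact and makes at most $Q$ expected queries for every $a\in B$. Run it with $a\sim\Nor(0,I)$. Let $X$ be its output, and let $\hat a$ be the projection of $X/2$ onto $B$, or zero if the sampler does not halt.

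Each query reveals one linear functional of $a$. Given the internal randomness of the sampler and the first $k$ answers, $a$ is therefore Gaussian, and its covariance is a projection of rank at least $d-k$. On the event that the sampler halts after $k$ queries, the conditional mean of $|\hat a-a|^2$ is at least $d-k$. Hence
$$
\E|\hat a-a|^2\ge(d-Q)\,\mathbb P(a\in B).
$$
For $a\in B$ we have $X=a+\xi$ with $\xi$ conditionally standard Gaussian, and $|\hat a-a|\le|\xi-a|/2$. For $a\notin B$ we have $|\hat a-a|\le2|a|$. Thus
$$
\E|\hat a-a|^2\le d/2+4\,\E\big[|a|^2\ind\{a\notin B\}\big].
$$
The last term and $\mathbb P(a\notin B)$ are exponentially small in $d$, so $Q\ge d/2-o(1)$. \qed

\end{document}
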